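# Every connected space is a classifying space for fibrations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every connected space is homotopy equivalent to $B\mathrm{aut}(X)$ for some simply connected CW complex $X$. The construction is compatible with localization and preserves finite type. In particular, every simply connected rational homotopy type occurs as $B\mathrm{aut}_1(X)$, which solves Schlessinger's realization problem. The main tool is an analogue of the Sullivan conjecture for maps out of infinite products of spheres.

## 1. Introduction

Let $\mathrm{aut}(X)$ be the monoid of self-homotopy equivalences of a space $X$. Write $\mathrm{aut}_1(X)$ for its identity component and $\mathcal E(X)$ for its group of components. The space $B\mathrm{aut}(X)$ classifies fibrations with fibre $X$ [Ma], and $B\mathrm{aut}_1(X)$ is its universal cover. Two old problems ask what this space can be.

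* **Schlessinger's problem** (see [FHT, p. 519], [LS]). Is every simply connected rational homotopy type of the form $B\mathrm{aut}_1(X)$?
* **Kahn's problem** [K]. Which groups are of the form $\mathcal E(X)=\pi_1B\mathrm{aut}(X)$ with $X$ simply connected?

### Previous results

Schlessinger's problem has been settled only for special families. Lupton and Smith [LS] realized certain products of two rational Eilenberg–Mac Lane spaces. They also showed that $\mathbb CP^2$ and $S^4$ cannot be realized by a simply connected $X$ with finite-dimensional rational homotopy. For that class of $X$, Bai, Liu and Zha excluded all even spheres [BLZ1] and decided which products $K(\mathbb Q,n)\times K(\mathbb Q,n+2)$ occur [BLZ2]. They announce a realization of even spheres outside that class, and they record the general problem as open.

More is known about $\pi_1$ alone. Costoya and Viruel [CV1] realized every finite group by a rational elliptic space. Arbitrary groups are realized by localized complexes in [Ben] and [P]. Costoya and Viruel [CV2] also asked which modules over a group $\Gamma$ occur as $\pi_k(X)$ with $\mathcal E(X)\cong\Gamma$. They realized the faithful finite-dimensional rational representations of finite groups.

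### Results

We realize the whole homotopy type of the classifying space, integrally and without restrictions. A simply connected space has *finite type* if its homology groups are finitely generated.

**Theorem A.** *Let $Y$ be a connected space with fundamental group $\Gamma$ and universal cover $\widetilde Y$. Let $T$ be any simply connected pointed $\Gamma$-CW complex, for example a point, and let $d\ge2$. There is a fibration over $Y$ whose fibre is a simply connected CW complex $X$ with the following properties.*

1. *The classifying map $Y\to B\mathrm{aut}(X)$ is a weak homotopy equivalence.*
2. *For every subring $R\subseteq\mathbb Q$, the composite $Y\to B\mathrm{aut}(X)\to B\mathrm{aut}(X_R)$ induces isomorphisms*
$$\Gamma\cong\pi_1B\mathrm{aut}(X_R),\qquad \pi_n(Y)\otimes R\cong\pi_nB\mathrm{aut}(X_R)\quad(n\ge2).$$
3. *$T$ is a retract of $X$. The inclusion is $(d-1)$-connected and commutes up to homotopy with each element of $\Gamma\cong\mathcal E(X)$.*
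4. *If $\Gamma$ is finite and $\widetilde Y$ and $T$ have finite type, then $X$ has finite type.*

**Corollary 1 (Schlessinger's problem).** *Every simply connected rational space $Y$ is equivalent to $B\mathrm{aut}_1(X)=B\mathrm{aut}(X)$ for a simply connected rational space $X$. If $Y$ has finite $\mathbb Q$-type, then $X$ can be chosen of finite $\mathbb Q$-type.*

**Corollary 2.** *A connected space $Y$ is equivalent to $B\mathrm{aut}(X)$ for a simply connected $R$-local space $X$ if and only if $\pi_n(Y)$ is an $R$-module for every $n\ge2$. In particular, every topological group is weakly equivalent, as a loop space, to $\mathrm{aut}(X)$ for a simply connected $X$.*

**Corollary 3 (the Costoya–Viruel question).** *For every group $\Gamma$, every $\mathbb Z\Gamma$-module $M$ and every $k\ge2$, there is a simply connected CW complex $X$ with $\mathcal E(X)\cong\Gamma$ and $\pi_k(X)\cong M$ as modules.*

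Our spaces are infinite-dimensional. Some largeness is unavoidable, as the non-realization theorems above show.

### Method

The starting point is Berglund's formula for the homotopy groups of $\mathrm{Map}(B,X_{\mathbb Q})$ as twisted homology, which allows the source $B$ to be infinite [Ber]. When $B$ is an infinite product of odd spheres, this is Koszul cohomology over a polynomial ring in infinitely many variables. Such cohomology vanishes on free modules.

Sections 2 and 3 prove an integral, nonlinear form of this vanishing, Theorem B. It is modelled on the Sullivan conjecture [Mi], but does not use it. It says that after gluing $Z\times B$ to a space along $Z$, the subspace $B$ can move only within $Z\times B$.

Section 4 uses this to prescribe the deformations of a given subspace. In Sections 5 and 6 we build $X=U\cup_KV$, where $U$ and $V$ cannot move in $X$ and the deformations of $K$ are parametrized by $\widetilde Y$. The identity component of $\mathrm{aut}(X)$ then consists of "Dehn twists" along $K$ and is equivalent to $\Omega\widetilde Y$. The other components are controlled by attaching labels, in the spirit of Frucht [F].

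### Conventions and standard facts

Spaces are compactly generated and of CW homotopy type. Mapping spaces are considered up to weak equivalence, which we call equivalence. A *local system* on $B$ is a homotopy coherent diagram of spaces or spectra indexed by the $\infty$-groupoid $B$. Its homotopy limit, the space or spectrum of sections, is written $\mathrm{Sec}(B;-)$. A *spectrum with $H$-action* is a local system of spectra on $BH$. We write $\mathbb S^n=\Sigma^\infty S^n$.

Fix $R\subseteq\mathbb Q$, and write $LE=E_R$ for the localization of a simply connected space. The case $R=\mathbb Z$ is included. None of our constructions depends on $R$. We use the following facts.

**(F1)** [BK] Localization tensors homotopy and reduced homology with $R$, and preserves fibre sequences of simply connected spaces. Moreover, $\mathrm{Map}(LE,LE')\simeq\mathrm{Map}(E,LE')$, and $\Sigma^\infty LE$ is the $R$-localization of $\Sigma^\infty E$.

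**(F2)** [Mat] For spaces over a fixed base, taking homotopy fibres commutes with homotopy pushouts.

**(F3)** (The Goodwillie tower of the identity [G], [J].) For simply connected pointed $E$, there is a natural equivalence $E\simeq\operatorname{holim}_r\mathsf P_rE$. Here $\mathsf P_0E=*$, and there are natural fibre sequences
$$\mathsf P_rE\to\mathsf P_{r-1}E\to\Omega^\infty\Sigma\,\mathbb D_r(\Sigma^\infty E),\qquad \mathbb D_r(M)=(\partial_r\wedge M^{\wedge r})_{h\Sigma_r},$$
where $\partial_r$ is a finite spectrum with $\Sigma_r$-action.

## 2. A vanishing theorem

Fix $n\ge2$ and $j\ge1$. Let $Q$ be the space of $j$-tuples $(\omega_1,\dots,\omega_j)$ of paths in $S^n$ that start at the base point and have a common endpoint. The group $\Sigma_j$ permutes the paths. The endpoint defines a map of spectra with $\Sigma_j$-action
$$x\colon\Sigma^\infty Q_+\to\mathbb S^n,$$
where the target has trivial action.

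**Lemma 2.1.** *There is an integer $k(n,j)$ such that $x^{\wedge k}$ is $\Sigma_j$-equivariantly null for all $k\ge k(n,j)$.*

The proof combines the Euler class argument of Quillen and Venkov [QV] with a standard nilpotence argument as in [HS].

*Proof.* We show, by induction on the order of a subgroup $H\le\Sigma_j$, that some smash power of $x$ is $H$-equivariantly null.

Say that $x$ is *nilpotent on* a spectrum $E$ with $H$-action if $x^{\wedge l}\wedge\mathrm{id}_E$ is equivariantly null for some $l$. This property is preserved by suspension. It is also preserved by extensions. Indeed, let $E'\to E\to E''$ be a cofibre sequence with $x^{\wedge a}\wedge\mathrm{id}_{E'}$ and $x^{\wedge b}\wedge\mathrm{id}_{E''}$ null. Then $x^{\wedge b}\wedge\mathrm{id}_E$ lifts to $\mathbb S^{nb}\wedge E'$, so $x^{\wedge(a+b)}\wedge\mathrm{id}_E$ is null.

Smashing with $(H/H')_+$ is restriction to $H'$ followed by induction. By the inductive hypothesis, $x$ is therefore nilpotent on $\Sigma^\infty(H/H')_+$ for every proper subgroup $H'$. Hence it is nilpotent on $\Sigma^\infty C_+$ for every finite $H$-CW complex $C$ without $H$-fixed points.

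Choose an $H$-orbit $O\subseteq\{1,\dots,j\}$. Write the permutation representation $(\mathbb R^n)^O$ as $\mathbb R^n\oplus\xi$, where the first summand is the diagonal. Then $\xi^H=0$, so the unit sphere $S(\xi)$, which may be empty, has no fixed points. Choose $l$ such that $x^{\wedge l}\wedge\mathrm{id}_{S(\xi)_+}$ is null.

The composite of $Q_+\to S^n$ with the diagonal
$$S^n\to(S^n)^{\wedge O}=S^n\wedge S^\xi$$
is $H$-equivariantly null, by the homotopy $s\mapsto\bigwedge_{i\in O}\omega_i(s)$. The cofibre sequence $S(\xi)_+\to S^0\to S^\xi$ shows that $x$ factors through $\mathbb S^n\wedge S(\xi)_+$. Therefore $x^{\wedge l}\wedge x$ is null. ∎

**Definition.** A *block* is a CW complex $B=\bigcup_iB^{(i)}$, where
$$B^{(i)}=(S^{n_1})^{k_1}\times\dots\times(S^{n_i})^{k_i},\qquad 3\le n_1<n_2<\cdots,$$
and $k_i\ge k(n_i,j)$ for all $j\le i$.

Blocks have finite type, and there are blocks of arbitrarily high connectivity. For $b\in B$, let $P_b$ be the space of paths from the base point to $b$.

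**Proposition 2.2.** *Let $B$ be a block, let $j\ge1$, and let $C$ be a bounded below spectrum with $\Sigma_j$-action. Put $F(W)=(C\wedge(W^j)_+)_{h\Sigma_j}$. Then*
$$\mathrm{Sec}\big(B;\,b\mapsto F(P_b)\big)\simeq0.$$

*Proof.* Let $P^{(i)}$ denote the local system of path spaces on $B^{(i)}$, and also its pullbacks along projections. The connectivity of $P\to P^{(i)}$ tends to infinity with $i$. Since $C$ is bounded below, $F(P)\simeq\operatorname{holim}_iF(P^{(i)})$. Also $B=\operatorname{hocolim}_iB^{(i)}$. Passing to the diagonal in the resulting double limit gives
$$\mathrm{Sec}(B;F(P))\simeq\operatorname{holim}_iG_i,\qquad G_i=\mathrm{Sec}(B^{(i)};F(P^{(i)})).$$
It suffices to show that the transition map $G_i\to G_{i-1}$ is null for $i>j$.

Write $B^{(i)}=B^{(i-1)}\times M$, where $M=(S^n)^k$, $n=n_i$ and $k=k_i$. Correspondingly write $P^{(i)}=P'\times P''$, and put $G=G_{i-1}$. The transition map is
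$$G_i\xrightarrow{\ \alpha\ }\mathrm{Sec}(B^{(i-1)}\times M;F(P'))=G^{M_+}\xrightarrow{\ \mathrm{ev}\ }G,$$
where $\alpha$ is induced by $P''\to*$, and $\mathrm{ev}$ is evaluation at the base point.

Let $c\colon M_+\to S^{nk}$ be the smash product of $k$ copies of $S^n_+\to S^n$. Regard it as a map of constant local systems $\mathbb S^0\to\mathbb S^{nk}$ on $M$. Consider the composite
$$\Sigma^\infty\big((P''_b)^j\big)_+\longrightarrow\mathbb S^0\xrightarrow{\ c(b)\ }\mathbb S^{nk}\qquad(b\in M).\tag{1}$$
A map from a local system to a constant one is the same as a map out of its homotopy colimit. Here that colimit is $\Sigma^\infty(Q^k)_+$, and the map is $x^{\wedge k}$. By Lemma 2.1, the composite (1) is null as a map of local systems of spectra with $\Sigma_j$-action.

Smash (1) with $C\wedge((P')^j)_+$, take homotopy orbits, and take sections. It follows that
$$G_i\xrightarrow{\ \alpha\ }G^{M_+}\xrightarrow{\ c\cdot\ }(\Sigma^{nk}G)^{M_+}$$
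is null. It remains to show that $\mathrm{ev}$ factors through multiplication by $c$.

The map $S^n_+\to S^n$ has a stable section. Hence $c$ has a stable section $s\colon\mathbb S^{nk}\to\Sigma^\infty M_+$. The composite of $c\cdot$ with $s^*\colon(\Sigma^{nk}G)^{M_+}\to G$ is precomposition with the class of
$$(c\wedge\mathrm{id})\circ\Delta\circ s\quad\text{in}\quad\pi_0(\Sigma^\infty M_+)\cong\mathbb Z.$$
This class maps to $cs=1$ under $M_+\to S^0$. It is therefore the class of the base point, and $s^*\circ(c\cdot)\simeq\mathrm{ev}$. ∎

## 3. Maps out of a block

Let $W$ be a simply connected space with a map $q\colon W\to B$ to a block. Call $h\colon B\to LW$ *regular* if $Lq\circ h\colon B\to LB$ is an isomorphism on $H_*(-;R)$. The regular maps form a union of components $\mathrm{Map}(B,LW)^{\mathrm{reg}}$.

**Theorem B.** *Let $Z\to X$ be any map of simply connected spaces, and let $B$ be a block. Form the homotopy pushout $W=X\cup_Z(Z\times B)$. Let $q\colon W\to B$ be constant on $X$ and the projection on $Z\times B$. Then*
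$$\mathrm{Map}(B,L(Z\times B))^{\mathrm{reg}}\longrightarrow\mathrm{Map}(B,LW)^{\mathrm{reg}}$$
*is an equivalence.*

*Proof.* By (F1), we may replace the source $B$ by $LB$. Both sides then map to $\mathrm{aut}(LB)$, equivariantly for the action of $\mathrm{aut}(LB)$ by precomposition. It therefore suffices to compare the homotopy fibres over the identity.

By (F2), the homotopy fibre of $q$ over $b$ is the homotopy pushout
$$W_b=(X\times P_b)\cup_{Z\times P_b}Z.$$
It is simply connected by van Kampen's theorem. By (F1), we must show that
$$\mathrm{Sec}(B;LZ)\longrightarrow\mathrm{Sec}(B;\,b\mapsto LW_b)\tag{2}$$
is an equivalence.

A base point of $Z$ makes $Z\to W_b$ a map of local systems of pointed spaces. Its cofibre is $(X/Z)\wedge(P_b)_+$, where $X/Z$ is the mapping cone. We obtain a cofibre sequence of local systems
$$E\longrightarrow\Sigma^\infty LW_b\longrightarrow E''\wedge(P_b)_+,$$
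in which $E=\Sigma^\infty LZ$ and $E''=(\Sigma^\infty X/Z)_R$ are constant and bounded below.

Use the natural filtration of the $r$-th smash power of a cofibre sequence by the number of factors in the quotient. It gives a finite filtration of the cofibre of $\mathbb D_r(E)\to\mathbb D_r(\Sigma^\infty LW_b)$. The successive quotients are
$$\big(C_j\wedge(P_b^{\,j})_+\big)_{h\Sigma_j},\qquad C_j=(\partial_r\wedge E^{\wedge(r-j)})_{h\Sigma_{r-j}}\wedge(E'')^{\wedge j},\qquad1\le j\le r.$$
Each $C_j$ is constant and bounded below. By Proposition 2.2, the map $\mathbb D_r(E)\to\mathbb D_r(\Sigma^\infty LW_b)$ is an equivalence on sections.

Taking sections commutes with $\Omega^\infty$ and with homotopy limits. By (F3) and induction on $r$, the map $\mathsf P_rLZ\to\mathsf P_rLW_b$ is an equivalence on sections. The limit over $r$ is (2). ∎

## 4. Rigidification

Let $S$ be a simply connected simplicial complex, and choose a block $B_v$ for each vertex $v$. Using barycentric coordinates, put
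$$D_v=\{x\in S: x_v\ge x_w\text{ for all }w\},\qquad D_\sigma=\bigcap_{v\in\sigma}D_v,\qquad B^\sigma=\prod_{v\in\sigma}B_v,$$
where $\sigma$ is a nonempty simplex. The space $D_\sigma$ is the nerve of the poset of simplices containing $\sigma$, so it is contractible. Define the CW complex
$$S^+=\bigcup_\sigma D_\sigma\times B^\sigma=\{(x,(b_v)):b_v=*\text{ unless }x\in D_v\}.$$
This is the Bousfield–Kan model of $\operatorname{hocolim}_\sigma B^\sigma$. It contains $S=\operatorname{hocolim}_\sigma *$ as a retract. It also contains a copy $\{v\}\times B_v$ of each block.

The cellular differentials of the blocks vanish, and each $D_\sigma$ is contractible. Hence
$$H_*(S^+,S)\cong\bigoplus_\sigma\widetilde H_*\Big(\bigwedge_{v\in\sigma}B_v\Big).\tag{3}$$

Now let $f\colon Y'\times S\to X$ be a map, with $Y'$ and $X$ simply connected. Put
$$X^+=X\cup_f(Y'\times S^+).$$
There is a retraction $r\colon X^+\to X$. There are also maps $q_v\colon X^+\to B_v$, constant on $X$ and given by the coordinate $b_v$ on $Y'\times S^+$. Call a map $S^+\to LX^+$ *regular* if its restriction to each $B_v$ is regular with respect to $q_v$. The tautological map $Y'\times S^+\to X^+$ gives a map $Y'\to\mathrm{Map}(S^+,LX^+)^{\mathrm{reg}}$.

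**Proposition 4.1.** *Suppose that, for some $m$, the complex $S$ is $m$-connected and $\pi_i(Y')=0$ for $i>m$. Then the map $h\mapsto Lr\circ h|_S$ factors up to homotopy as*
$$\mathrm{Map}(S^+,LX^+)^{\mathrm{reg}}\longrightarrow H\longrightarrow\mathrm{Map}(S,LX),$$
*where the composite $Y'\to\mathrm{Map}(S^+,LX^+)^{\mathrm{reg}}\to H$ is an $R$-localization.*

*Proof.* Put $Z_\varnothing=X^+$. For a nonempty simplex $\sigma$, put
$$Z_\sigma=Y'\times\{(x,b)\in S^+:x\in D_\sigma\}.$$
There are compatible maps $Z_\tau\to Z_\sigma$ for $\sigma\subseteq\tau$, so every $q_v$ is defined on every $Z_\sigma$. For a simplex $\rho$, call a map $B^\rho\to LZ_\sigma$ regular if it is regular on $B_v$ for each $v\in\rho$. We claim that
$$\mathrm{Map}(B^\rho,LZ_\rho)^{\mathrm{reg}}\xrightarrow{\ \simeq\ }\mathrm{Map}(B^\rho,LX^+)^{\mathrm{reg}}.\tag{4}$$

Let $\tau=\sigma\sqcup\{v\}\subseteq\rho$, where $\sigma$ may be empty. Let $Z'\subseteq Z_\tau$ and $X'\subseteq Z_\sigma$ be the subspaces on which $q_v=*$. Then
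$$Z_\tau=Z'\times B_v,\qquad Z_\sigma=X'\cup_{Z'}(Z'\times B_v).$$
Both $Z'$ and $X'$ are simply connected. Indeed, up to homotopy they are obtained from $Y'\times D_\tau$, $Y'\times D_\sigma$ or $X$ by attaching cells of dimension at least $3$. Theorem B gives
$$\mathrm{Map}(B_v,LZ_\tau)^{\mathrm{reg}}\simeq\mathrm{Map}(B_v,LZ_\sigma)^{\mathrm{reg}}.$$
Apply $\mathrm{Map}(B^{\rho\smallsetminus v},-)$, noting that $B^{\rho\smallsetminus v}$ is connected. Then restrict to the components that are also regular at the other vertices of $\rho$. This gives
$$\mathrm{Map}(B^\rho,LZ_\tau)^{\mathrm{reg}}\simeq\mathrm{Map}(B^\rho,LZ_\sigma)^{\mathrm{reg}}.$$
Adding the vertices of $\rho$ one at a time proves (4).

Evaluation at the base point of $B^\rho$, followed by the retractions $Z_\rho\to Y'\times D_\rho$ and $r$, gives a commutative square, natural in $\rho$:
$$\begin{array}{ccc}\mathrm{Map}(B^\rho,LZ_\rho)^{\mathrm{reg}}&\xrightarrow{\ \simeq\ }&\mathrm{Map}(B^\rho,LX^+)^{\mathrm{reg}}\\ \downarrow&&\downarrow\\ L(Y'\times D_\rho)&\longrightarrow&LX.\end{array}$$
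Take homotopy limits over the nonempty simplices. The right vertical map becomes $h\mapsto Lr\circ h|_S$. It therefore factors through
$$H=\operatorname{holim}_\rho L(Y'\times D_\rho)\simeq\operatorname{holim}_\rho LY'=\mathrm{Map}(S,LY').$$

The inclusions $Y'\times D_\rho\times B^\rho\subseteq Z_\rho$ lift the tautological map from $Y'$ to the limit of the upper left corners. The resulting map $Y'\to\mathrm{Map}(S,LY')$ sends $y$ to the constant map at its image. Since $S$ is $m$-connected and $LY'$ has no homotopy above degree $m$, the inclusion of constant maps $LY'\to\mathrm{Map}(S,LY')$ is an equivalence. ∎

## 5. Construction of $X$

Let $Y$, $\Gamma$, $T$ and $d$ be as in Theorem A. We call the situation of Theorem A(4) the *finite type case*. Choose $y_0\in\widetilde Y$ and a $\Gamma$-equivariant Postnikov tower
$$\widetilde Y\to\cdots\to Y_{m+1}\xrightarrow{\ p\ }Y_m\to\cdots\to Y_1,\qquad\pi_i(Y_m)=0\text{ for }i>m.$$
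For example, model $Y$ by a Kan complex and realize the functorial Postnikov tower of its universal cover.

### 5.1. Configurations

A *configuration* consists of the following $\Gamma$-spaces and equivariant maps.

* A zigzag of cofibrations $K_1\leftarrow J_1\to K_2\leftarrow J_2\to\cdots$, with $K_m$ and $J_m$ both $m$-connected. Its colimit is denoted by $K$.
* Simply connected spaces $U$ and $V$, and a cofibration $K\to V$.
* Maps $f_m\colon Y_m\times K_m\to U$ satisfying $f_{m+1}(y,a)=f_m(py,a)$ for $a\in J_m$.

The maps $f_m$ assemble to a map $f\colon\widetilde Y\times K\to U$. For $y\in\widetilde Y$, let
$$X_y=\operatorname{colim}\big(U\xleftarrow{\ f(y,-)\ }K\longrightarrow V\big),\qquad X=X_{y_0}.$$
These spaces are simply connected. By (F2), they are the homotopy fibres of
$$\widetilde E=(\widetilde Y\times U)\cup_{\widetilde Y\times K}(\widetilde Y\times V)\longrightarrow\widetilde Y.$$
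Thus $\widetilde E/\Gamma\to Y$ has homotopy fibre $X$. It receives maps over $Y$ from $\widetilde Y\times_\Gamma U$ and $\widetilde Y\times_\Gamma V$. Consequently the monodromy $\mu_\gamma\in\mathcal E(X)$ of $\gamma\in\Gamma$ is compatible up to homotopy with the action of $\gamma$ on $U$ and on $V$.

The *pieces* of a configuration are $U$, $V$, the $K_m$ and the $J_m$. Put $Y_A=*$ for $A=U,V$, and $Y_A=Y_m$ for $A=K_m,J_m$. Each piece has a structure map
$$f_A\colon Y_A\times A\to X.$$

**Enlarging a piece.** Suppose that $A^+$ is obtained from a piece $A$ by equivariantly attaching cells of dimension at least $3$, and that $A^+$ retracts onto $A$. If $A$ is $K_m$ or $J_m$, suppose also that the cells have dimension at least $m+2$. We define a new configuration.

If $A$ is $U$ or $V$, simply replace it by $A^+$.

If $A$ is $K_m$ or $J_m$, replace it by $A^+$. In the case $A=J_m$, also replace $K_m$ and $K_{m+1}$ by their pushouts along $A\to A^+$. In both cases the new colimit is $K^+=K\cup_AA^+$. Put
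$$V^+=V\cup_AA^+,\qquad U^+=U\cup_{Y_m\times A}(Y_m\times A^+).$$
Extend $f_m$ tautologically. When $A=J_m$, extend $f_{m+1}$ by $(y,a)\mapsto(py,a)$ for $a\in A^+$.

In every case the new space is
$$X^+=X\cup_{Y_A\times A}(Y_A\times A^+).\tag{5}$$
For $A=K_m$ or $J_m$, this follows from $U^+\cup_{K^+}V^+=U^+\cup_KV$. In particular, $X^+$ retracts onto $X$. All the new structure maps extend the old ones.

### 5.2. The sequence of enlargements

Start with
$$K_1=\bigvee_{\gamma\in\Gamma}S^d,\qquad V=K_1,\qquad U=T\vee K_1,\qquad f(y,a)=a,$$
and let all other pieces be the base point. The group $\Gamma$ permutes the spheres. Denote their rational homology classes by $e_\gamma$.

We modify the configuration at times $t=0,1,2,\dots$. Write $X_t$ and $A_t$ for the space and its pieces before step $t$. Put $N_t=3^{t+1}d$. Step $t$ will use only cells of dimension at least $N_t$. Fix a list of the pieces in which each occurs infinitely often.

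**Even $t$: rigidify the next piece $A$ on the list.** Choose a simplicial complex $S$ with a free simplicial $\Gamma$-action and an equivariant map $S\to A_t$ that is an equivalence of underlying spaces. To obtain one, choose a simplicial complex equivalent to $E\Gamma\times_\Gamma A_t$ and take the induced $\Gamma$-cover.

Choose blocks $B_v$, constant on $\Gamma$-orbits of vertices, whose spheres have dimension at least $N_t$. If $A$ is $K_m$ or $J_m$, also require dimension at least $m+2$. Then $\Gamma$ acts on $S^+$. Enlarge $A_t$ to $A_t\cup_SS^+$.

In the finite type case, take $S$ countable, and choose the blocks so that only finitely many have connectivity below any given bound.

We say that the blocks $B_v$ are *created in $A$*, and we call their sphere factors *markers*. The group $\Gamma$ permutes the markers. Each block $B$ comes with a map $q_B\colon X_{t+1}\to B$, which extends to all later stages by the retractions. This map is the identity on $B$ and is constant on every other block. Hence the markers have linearly independent classes in rational homology. We write $u$ both for a marker and for its class.

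**Odd $t$: label the markers.** Put $N=N_t$ and $\kappa=\dim H_N(X_t;\mathbb Q)$. For the existing markers $u$ of dimension $|u|<N$, choose distinct cardinals $\lambda_u>\kappa$ such that
$$\lambda_u<\lambda_{u'}\quad\Longrightarrow\quad\lambda_u+\kappa<\lambda_{u'}.\tag{6}$$
Choose them finite if $\kappa$ and the number of these markers are finite. Otherwise, distinct infinite cardinals greater than $\kappa$ will do. Let $W_u$ be a wedge of $\lambda_u$ copies of $S^N$.

For each such $u$, let $A=U$ if $u$ was created in $U$, and let $A=V$ otherwise. Choose a map $\alpha_u\colon S^d\vee S^{|u|}\to A_t$ representing $e_1$ and $u$. Enlarge $A_t$ by attaching
$$\Gamma\times(S^d\vee S^{|u|})\times W_u$$
along $\Gamma\times(S^d\vee S^{|u|})\times\{*\}$, using the map $(\gamma,z)\mapsto\gamma\alpha_u(z)$. Do this for all these $u$ simultaneously.

### 5.3. The limit

Take the union of the configurations. From now on, $U,V,K,K_m,J_m$ and $X$ refer to this union. Its cofibrations are inclusions of subcomplexes of cell complexes, so it is again a configuration.

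The connectivities of the compatible retractions $X\to X_t$ tend to infinity. Therefore
$$LX\simeq\operatorname{holim}_tLX_t.\tag{7}$$

The space $X$ retracts onto $X_0=T\vee\bigvee_\Gamma S^d$, and hence onto $T$. Up to homotopy, it is obtained from $T$ by attaching cells of dimension at least $d$. Since $T\subseteq U$ is $\Gamma$-invariant, Theorem A(3) will follow from Theorem A(1).

In the finite type case, every $Y_m$ has finite type. Inductively, each enlargement has relative homology $H_*(A^+,A)$ of finite type. At even steps this follows from (3) and the choice of blocks. At odd steps only finitely many cells are attached. The cofibre of the change in any piece, or in $X_t$, is built from the spaces $A^+/A$ and $(Y_A)_+\wedge(A^+/A)$. Thus all pieces and all $X_t$ have finite type, which also justifies the countable choice of $S$. Homology stabilizes in each degree, so $X$ has finite type. This proves Theorem A(4).

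## 6. The self-equivalences of $LX$

Let $\iota\colon X\to LX$ be the localization map. We identify $\mathrm{Map}(LX,LX)$ with $\mathrm{Map}(X,LX)$.

For a piece $A$, call a map $A\to LX$ *regular* if it is regular, with respect to $q_B$, on every block $B$ created in $A$.

**Lemma 6.1.** *For every piece $A$, the map $Y_A\to\mathrm{Map}(A,LX)^{\mathrm{reg}}$ adjoint to $\iota f_A$ is an $R$-localization. In particular, $\mathrm{Map}(U,LX)^{\mathrm{reg}}$ and $\mathrm{Map}(V,LX)^{\mathrm{reg}}$ are contractible.*

*Proof.* Let $M_t\subseteq\mathrm{Map}(A_t,LX_t)$ consist of the maps that are regular on the blocks created in $A$ before time $t$. Restriction and retraction give maps $M_{t+1}\to M_t$. By (7) and $A\simeq\operatorname{hocolim}_tA_t$, we have
$$\mathrm{Map}(A,LX)^{\mathrm{reg}}\simeq\operatorname{holim}_tM_t.$$

Suppose that $A$ is rigidified at time $t$. By (5), Proposition 4.1 applies with $Y'=Y_A$. It factors the transition map as
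$$M_{t+1}\to H_t\to\mathrm{Map}(A_t,LX_t),$$
where $Y_A\to H_t$ is an $R$-localization. Since $H_t$ is connected and $Y_A$ maps into $M_t$, the space $H_t$ maps into $M_t$.

This happens for infinitely many $t$. Insert these spaces $H_t$ into the tower. By cofinality, the limit is $\operatorname{holim}H_t$. The maps between the $H_t$ are equivalences, because they are maps between $R$-localizations of $Y_A$ that are compatible with the maps from $Y_A$. The lemma follows. ∎

**Lemma 6.2.** *The map $\Phi\colon\widetilde Y\to\mathrm{Map}(K,LX)$, given by $\Phi(y)=\iota\circ f(y,-)$, is an $R$-localization onto the component of $\iota|_K$.*

*Proof.* The space $\mathrm{Map}(K,LX)$ is the homotopy limit of
$$\mathrm{Map}(K_1,LX)\to\mathrm{Map}(J_1,LX)\leftarrow\mathrm{Map}(K_2,LX)\to\cdots.$$
By Lemma 6.1, the components containing the restrictions of $\iota$ form the diagram
$$LY_1\xrightarrow{\ \simeq\ }LY_1\leftarrow LY_2\xrightarrow{\ \simeq\ }LY_2\leftarrow\cdots.$$
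Its homotopy limit is a union of components of $\mathrm{Map}(K,LX)$. That limit is $\operatorname{holim}_mLY_m\simeq L\widetilde Y$, which is connected, and $\Phi$ corresponds to the localization map. ∎

**Proposition 6.3.** *A map $X\to LX$ whose restrictions to $U$ and $V$ are regular is homotopic to $\iota$. Moreover, the monodromy $\Omega\widetilde Y\to\mathrm{aut}_1(LX)$ induces isomorphisms*
$$\pi_n(\Omega\widetilde Y)\otimes R\cong\pi_n\mathrm{aut}_1(LX)\qquad(n\ge1).$$

*Proof.* For $y\in\widetilde Y$, let $\mathcal N_y$ be the homotopy fibre of
$$\mathrm{Map}(X_y,LX)\to\mathrm{Map}(U,LX)\times\mathrm{Map}(V,LX)$$
over $(\iota|_U,\iota|_V)$. By Lemma 6.1, the map $\mathcal N_{y_0}\to\mathrm{Map}(X,LX)$ is an equivalence onto the subspace of maps that are regular on $U$ and $V$.

The space $X_y$ is a homotopy pushout. Hence $\mathcal N_y$ is, naturally in $y$, the space of paths in $\mathrm{Map}(K,LX)$ from $\Phi(y)$ to $\iota|_K=\Phi(y_0)$. By Lemma 6.2,
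$$\mathcal N_{y_0}\simeq\Omega L\widetilde Y.$$
This space is connected, which proves the first assertion.

Transporting the point $\iota\in\mathcal N_{y_0}$ around loops gives a map $\Omega\widetilde Y\to\mathcal N_{y_0}$. In the description by paths, this map is $\Omega\Phi$, up to reversal of loops. In the description by maps out of $X_y$, it is the precomposition of $\iota$ with the monodromy of the family $X_y$, again up to reversal. The second assertion therefore follows from Lemma 6.2. ∎

It remains to determine the components of $\mathrm{aut}(LX)$. Write $H_*=H_*(X;\mathbb Q)=H_*(LX;\mathbb Q)$.

**Lemma 6.4.** *Let $\varphi$ be an automorphism of the graded coalgebra $H_*$. There is an element $\gamma\in\Gamma$ such that $\varphi(u)\in\mathbb Q^\times\cdot\gamma u$ for every marker $u$.*

*Proof.* Consider an odd step $t$, with its notation $N$, $\kappa$ and $\lambda_u$. Later steps do not change homology in degrees at most $2N$. In particular,
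$$H_N=H_N(X_t;\mathbb Q)\oplus\bigoplus_{\gamma,u}\mathsf W_{\gamma,u},\tag{8}$$
where $\mathsf W_{\gamma,u}$ is the degree $N$ homology of the copy of $W_u$ indexed by $\gamma$. It has dimension $\lambda_u$.

For $0<p<N$, let $\Delta_p\colon H_{p+N}\to H_p\otimes H_N$ be the indicated component of the coproduct. Classes from $X_t$ contribute a subspace of $H_p\otimes H_N(X_t;\mathbb Q)$ to its image. The new product cells contribute exactly the following subspaces:

* $e_\gamma\otimes\mathsf W_{\gamma,u}$, when $p=d$;
* $\gamma u\otimes\mathsf W_{\gamma,u}$, when $p=|u|$.

These cases are disjoint, since every marker has dimension greater than $d$.

For nonzero classes $a\in H_d$ and $a'\in H_p$, with $d<p<N$, define
$$\nu(a,a')=\dim\{w\in H_N: a\otimes w\in\operatorname{im}\Delta_d,\ \ a'\otimes w\in\operatorname{im}\Delta_p\}.$$
The subspace in this definition splits according to (8). It contains $\mathsf W_{\gamma,u}$ if $a$ is proportional to $e_\gamma$ and $a'$ is proportional to $\gamma u$. Otherwise it meets that summand trivially. At most one pair $(\gamma,u)$ satisfies these conditions, and the first summand of (8) contributes dimension at most $\kappa$. By (6),
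$$\lambda_u\le\nu(a,a')\le\lambda_u+\kappa\iff a\in\mathbb Q^\times e_\gamma\text{ and }a'\in\mathbb Q^\times\gamma u\text{ for some }\gamma.$$

The function $\nu$ is invariant under $\varphi$. Applying this to $(e_1,u)$ gives an element $\gamma$ with $\varphi(e_1)\in\mathbb Q^\times e_\gamma$ and $\varphi(u)\in\mathbb Q^\times\gamma u$. The first condition shows that $\gamma$ is independent of $u$ and of $t$. Every marker is labelled at some odd step, so the lemma follows. ∎

**Proposition 6.5.** *The monodromy $\Gamma\to\mathcal E(LX)$ is an isomorphism.*

*Proof.* It is injective because $\mu_\gamma$ sends $e_1$ to $e_\gamma$.

Let $\psi$ be a self-equivalence of $LX$. By Lemma 6.4, after composing with some $L\mu_\gamma^{-1}$, we may assume that $\psi_*u=c_uu$ for every marker $u$, with $c_u\in\mathbb Q^\times$. We show that $\psi$ is then homotopic to the identity.

Let $B$ be a block of the construction, and put $g=Lq_B\circ\psi\circ\iota|_B\colon B\to LB$. For a marker $u$ of $B$, the number $c_u$ is the degree of the composite
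$$S^{|u|}\to B\xrightarrow{\ g\ }LB\to LS^{|u|}.$$
Hence $c_u\in R$. The same argument for $\psi^{-1}$ shows that $c_u\in R^\times$.

Evaluation on the markers identifies the indecomposables of $H^*(B;R)$ with the dual of their span. So $g^*$ is an isomorphism on indecomposables, and is therefore surjective. It is bijective because cohomology is finitely generated and free in each degree. Thus $g$ is an $R$-homology equivalence.

It follows that $\psi\iota$ is regular on $U$ and on $V$. By Proposition 6.3, $\psi\iota\simeq\iota$, so $\psi\simeq\mathrm{id}$. ∎

**Proof of Theorem A.** Use the fibration associated with $\widetilde E/\Gamma\to Y$. The loop map of its classifying map is the monodromy. Propositions 6.3 and 6.5 therefore prove (2), and (1) is the case $R=\mathbb Z$. Parts (3) and (4) were established in §5.3. ∎

## 7. Proofs of the corollaries

*Corollary 1.* Apply Theorem A with $T=*$, and rationalize the resulting space. By part (2), its classifying space is simply connected and equivalent to $Y$. If $Y$ has finite $\mathbb Q$-type, it is the rationalization of a simply connected CW complex of finite type [FHT, §9]. Apply the theorem to that complex instead, and use part (4). ∎

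*Corollary 2.* Sufficiency is Theorem A(2). Conversely, let $X$ be simply connected and $R$-local, and let $p$ be a prime invertible in $R$. The $p$-th power map is an equivalence on each loop space $\Omega_xX$. It is therefore an equivalence on
$$\Omega\,\mathrm{aut}(X)\simeq\mathrm{Sec}(X;\,x\mapsto\Omega_xX).$$
Hence $\pi_nB\mathrm{aut}(X)$ is uniquely $p$-divisible for $n\ge2$. For a topological group $G$, take $Y=BG$ and $R=\mathbb Z$. ∎

*Corollary 3.* Take $Y=K(\Gamma,1)$ and $d=k+2$. Let $T$ be the functorial model of $K(M,k)$ with its induced $\Gamma$-action. Apply parts (1) and (3) of Theorem A. ∎
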